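\documentclass[a4paper,11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,esint}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\newtheorem{remark}[thm]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\Mk}{\mathbb M^n_k}
\newcommand{\eps}{\varepsilon}
\newcommand{\de}{\,\mathrm d}
\newcommand{\dist}{\mathsf d}
\newcommand{\cR}{\mathcal R}
\newcommand{\Ao}{\mathring A}
\newcommand{\step}[1]{\smallskip\noindent\emph{Step #1.}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Scal}{Scal}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\inj}{inj}
\DeclareMathOperator{\sn}{sn}
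\DeclareMathOperator{\cs}{cs}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dv}{div}

\title{The isoperimetric problem on Riemannian manifolds\\ with scalar curvature bounded below at infinity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $n\ge3$ and $k\le0$. We prove that a complete noncompact Riemannian $n$-manifold has isoperimetric regions of every volume if its scalar curvature is at least $n(n-1)k$ outside a compact set and the isoperimetric inequality of the simply connected model of curvature $k$ holds on it asymptotically. In particular, the sharp Ricci bound in the existence theorem of Antonelli, Fogagnolo and Pozzetta can be replaced by the sharp scalar curvature bound together with an arbitrary lower Ricci bound. The result also covers asymptotically flat and asymptotically hyperbolic manifolds in all dimensions, with no rate of decay, and continuous metrics.

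The main step is a local reverse isoperimetric inequality at a prescribed volume. Its proof combines a second order monotonicity formula for a Hawking-type mass with an iteration along the Ricci flow.
\end{abstract}

\noindent\textbf{MSC (2020).} Primary: 49Q20, 53C21. Secondary: 53E20, 53C23.\\
\textbf{Keywords.} Isoperimetric problem, scalar curvature, Ricci flow, Gromov--Hausdorff convergence.

\tableofcontents

\section{Introduction}

Let $(M^n,g)$ be a connected, complete, noncompact Riemannian manifold without boundary, with distance $\dist$, volume $\vol$ and perimeter $P$. Its \emph{isoperimetric profile} is
\[
I(V):=\inf\{P(E):\vol(E)=V\},
\]
and a set attaining the infimum is an \emph{isoperimetric region}. Such a set need not exist, because part of a minimizing sequence may escape to infinity. For $k\le0$ we denote by $\Mk$ the simply connected model of constant sectional curvature $k$, and by $I_k$ its isoperimetric profile.

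Antonelli, Fogagnolo and Pozzetta \cite[Theorem 1.3]{AFP}, extending a theorem of Mondino and Nardulli \cite{MN}, proved that isoperimetric regions of every volume exist under two assumptions. The first is that $M$ is \emph{GH-asymptotic} to $\Mk$: along every diverging sequence of base points, $M$ converges to $\Mk$ in the pointed Gromov--Hausdorff sense. The second is that $\Ric\ge(n-1)k$ outside a compact set. The first assumption shows that an escaping volume $W$ costs at least $I_k(W)$ in perimeter. The second shows, by Bishop--Gromov comparison \cite{MJ}, that a geodesic ball of volume $W$ in $M$ costs no more.

In this paper we replace the Ricci curvature by the scalar curvature, in every dimension. Of the asymptotic assumption we keep only the following consequence.

\begin{defn}[Isoperimetric inequality at infinity]\label{def:inf}
We say that $(M^n,g)$ satisfies the \emph{isoperimetric inequality of $\Mk$ at infinity} if for all $\theta\in(0,1)$ and $L>0$ there is a compact set $\mathcal K$ such that
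\[
P(E)\ge\theta\, I_k(\vol(E))\qquad\text{for every $E\subset M\setminus\mathcal K$ with $\diam E\le L$.}
\]
\end{defn}

\begin{thm}[Existence]\label{thm:main}
Let $n\ge3$ and $k\le0$. Suppose that $(M^n,g)$ satisfies the isoperimetric inequality of $\Mk$ at infinity, and that $\Scal\ge n(n-1)k$ outside a compact set $\mathcal C$. Then for every $V>0$ there is an isoperimetric region of volume $V$, and $I(V)\le I_k(V)$.

The same holds if $g$ is only continuous and the scalar curvature bound holds in the approximate sense (Section \ref{sub:notation}).

If $g$ is smooth and no open subset of $M\setminus\mathcal C$ has constant sectional curvature $k$, then $I(V)<I_k(V)$ and every minimizing sequence has a subsequence converging in $L^1(M)$.
\end{thm}

\begin{cor}\label{cor:main}
Let $n\ge3$, $k\le0$, and $\Scal\ge n(n-1)k$ outside a compact set. Isoperimetric regions of every volume exist in each of the following cases.
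\begin{itemize}
\item[(a)] $M$ is GH-asymptotic to $\Mk$, and $\Ric\ge-K$ for some $K\in\R$.
\item[(b)] $M$ is $C^0$-locally asymptotic to $\Mk$. Here $g$ may be merely continuous, with the scalar curvature bound holding in the approximate sense.
\end{itemize}
\end{cor}

Item (a) contains \cite[Theorem 1.3]{AFP} for $n\ge3$; on surfaces the scalar and Ricci bounds coincide. The constant $K$ is arbitrary, but its existence cannot be dropped (Example \ref{ex:tree}). Item (b) applies to asymptotically flat and asymptotically hyperbolic manifolds, and requires neither a rate of decay nor a sign for the mass.

Let us compare these statements with earlier work. The mass decomposition of \cite{AFP} was extended to nonsmooth spaces in \cite{ANP} and applied to large volumes in \cite{ABFP}, always under lower Ricci bounds. Under scalar curvature bounds, the results for all volumes that we know of are three-dimensional. Carlotto, Chodosh and Eichmair \cite[Proposition K.1]{CCE} treated asymptotically flat $3$-manifolds with $\Scal\ge0$ and horizon boundary. They used an inequality of Shi \cite{ShiY}, which rests on the inverse mean curvature flow and the Gauss--Bonnet theorem; see also \cite{BF}. Antonelli, Fogagnolo, Nardulli and Pozzetta \cite{AFNP} considered case (b) with $n=3$ and $k=0$. They obtained isoperimetric regions along sequences of small and of large volumes, and for all volumes when $I$ is strictly increasing. Existence for all volumes without this assumption is posed as an open problem in \cite[Section 1.1]{AFNP}, and Corollary \ref{cor:main} settles it. Other results concern small volumes \cite{MN}, large volumes in asymptotically Schwarzschild manifolds \cite{EM}, and large volumes in asymptotically hyperbolic $3$-manifolds \cite{Cho}.

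Theorem \ref{thm:main} follows from a local statement, which takes the place of the comparison for geodesic balls. By a \emph{smooth domain} we mean a relatively compact open set with smooth boundary.

\begin{thm}[Local reverse isoperimetric inequality]\label{thm:local}
Given $n\ge3$, $\Lambda\ge1$ and $V>0$, there are $\theta\in(0,1)$ and $L>0$ with the following property. Let $k\in[-\Lambda,0]$, and let $B_L(p)$ be a relatively compact ball in a smooth Riemannian $n$-manifold such that
\[
\Scal\ge n(n-1)k\ \text{ on }B_L(p),\qquad P(E)\ge\theta\,I_k(\vol(E))\ \text{ for all }E\subset B_L(p).
\]
Then at least one of the following holds.
\begin{itemize}
\item[(1)] There is a smooth domain $E\Subset B_L(p)$ with $\vol(E)=V$ and $P(E)<I_k(V)$.
\item[(2)] $B_L(p)$ contains a geodesic ball isometric to the ball of volume $V$ in $\Mk$.
\end{itemize}
\end{thm}

Cheng \cite{Cheng2} proved, by asymptotic expansions, that an open set with $\Scal\ge n(n-1)k$ has constant curvature $k$ if its isoperimetric profile is at least $I_k$ for all small volumes. In Theorem \ref{thm:local} the volume is prescribed, and the curvature tensor may be arbitrarily large at that scale.

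The proof has two parts. We first consider a metric whose curvature is $\eta$-close to $k$ in a strong norm, and foliate a ball by spheres of almost constant mean curvature, in the spirit of \cite{Ye}. In dimension three the Hawking mass is monotone along such foliations by the Gauss--Bonnet theorem, an idea that goes back to \cite{CY,Bray}. In higher dimensions the total scalar curvature of the leaves produces a term of the wrong sign. We show that the variation of the lapse outweighs it, up to an error $O(\eta^3)$.

We then regularize a general metric by the Ricci flow, as is done for $C^0$ lower scalar curvature bounds in \cite{Bam,BG}. The errors cannot simply be sent to zero, since the gain in the isoperimetric inequality may be arbitrarily small. Instead we compare them with the gain. Suppose that (1) fails and that the curvature at time $t$ is close to $k$ to a high power of $t$. Carrying the leaves back to time $0$, we show that the same closeness holds at time $t/2$ on a slightly smaller ball. Iterating gives (2).

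\medskip
\textbf{Plan of the paper.} Section \ref{sec:prel} contains notation and two preliminary lemmas. Section \ref{sec:smooth} treats metrics of almost constant curvature. Section \ref{sec:flow} carries out the iteration and proves Theorem \ref{thm:local}. Theorem \ref{thm:main} is proved in Section \ref{sec:exist}. In Section \ref{sec:appl} we prove Corollary \ref{cor:main} and discuss the hypotheses.

\section{Definitions and preliminary results}\label{sec:prel}

\subsection{Models and sets of finite perimeter}\label{sub:notation}

Let $\sn$ solve $\sn''+k\sn=0$ with $\sn(0)=0$ and $\sn'(0)=1$, and put $\cs:=\sn'$, so that $\cs^2+k\sn^2=1$. Let $v(n,k,r)$ be the volume of a ball of radius $r$ in $\Mk$. Balls are isoperimetric in $\Mk$, so $I_k'(v(n,k,r))=(n-1)\cs(r)/\sn(r)$. Thus $I_k$ is increasing and concave, hence subadditive. Moreover $I_k(v)\ge I_0(v)=n\omega_n^{1/n}v^{(n-1)/n}$, and $I_k(v)/I_0(v)\to1$ as $v\to0$.

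For a smooth metric $g$ we let $\cR$ be the difference between its curvature tensor and the algebraic curvature tensor of constant curvature $k$ built from $g$. We also set
\[
Z:=\Ric-(n-1)k\,g,\qquad S:=\tr Z=\Scal-n(n-1)k .
\]

Following \cite{AFNP}, a continuous metric has $\Scal\ge n(n-1)k$ \emph{in the approximate sense} on an open set if it is a locally uniform limit of smooth metrics $g_j$ with $\Scal_{g_j}\ge n(n-1)k-\eps_j$ on that set, where $\eps_j\to0$. We say that $M$ is \emph{$C^0$-locally asymptotic} to $\Mk$ if it converges to $\Mk$ in the pointed $C^0$ sense along every diverging sequence of base points.

For smooth or continuous metrics, if $E$ has finite volume and perimeter and $y\in M$, then
\begin{equation}\label{eq:cut}
P(E\cap B_\rho(y))+P(E\setminus B_\rho(y))\le P(E)+2\frac{\mathrm d}{\mathrm d\rho}\vol(E\cap B_\rho(y))\qquad\text{for a.e. }\rho>0 .
\end{equation}

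\begin{lemma}\label{lem:carve}
Let $\theta\in(0,1]$ and $L>0$, and let $E$ have finite volume and perimeter. Suppose that $P(F)\ge\theta I_k(\vol(F))$ for every $F\subset E$ with $\diam F\le2L$. Then
\[
P(E)\ge\big(\theta-C(n)L^{-1}\vol(E)^{1/n}\big)\,I_k(\vol(E)).
\]
\end{lemma}

\begin{proof}
Cover $M$ by countably many balls $B_{L/2}(y_j)$ and let $E_1:=E$. Given $E_j$, put $\mu(\rho):=\vol(E_j\cap B_\rho(y_j))$. The function $\mu^{1/n}$ is nondecreasing and bounded by $\vol(E)^{1/n}$. Hence there is $\rho_j\in(L/2,L)$ at which \eqref{eq:cut} holds for $E_j$ and
\[
\mu'(\rho_j)\le 2nL^{-1}\vol(E)^{1/n}\mu(\rho_j)^{(n-1)/n}.
\]
Set $F_j:=E_j\cap B_{\rho_j}(y_j)$ and $E_{j+1}:=E_j\setminus F_j$. Since $I_k\ge I_0$,
\[
P(E_j)\ge P(E_{j+1})+\big(\theta-C(n)L^{-1}\vol(E)^{1/n}\big)I_k(\vol(F_j)).
\]
We may assume that the factor in parentheses is positive. The sets $F_j$ partition $E$, so we conclude by summing over $j$ and using the subadditivity of $I_k$.
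\end{proof}

\subsection{Smoothing by the Ricci flow}

For $u\in C^\infty_c$ with $\int u^2=1$ and $\tau>0$, Perelman's entropy \cite{Per} is
\[
\mathcal W(u,\tau):=\int\big(\tau(4|\nabla u|^2+\Scal\,u^2)-u^2\log u^2\big)-n-\frac n2\log(4\pi\tau).
\]
We denote by $\boldsymbol\nu(g,T)$ its infimum over all such $u$ and all $\tau\in(0,T)$. We use pseudolocality in the following form.

\begin{thm}[{\cite[Theorem 3.2]{LNN}}]\label{thm:LNN}
For every $\alpha>0$ there is $\delta=\delta(n,\alpha)>0$ such that the following holds. If $g$ is complete with bounded curvature and $\boldsymbol\nu(g,2T)\ge-\delta$, then the complete Ricci flow with bounded curvature starting at $g$ exists on $[0,T]$, and $|\Rm|\le\alpha/s$ at every time $s\in(0,T]$.
\end{thm}

We shall work with the normalized flow
\begin{equation}\label{eq:flow}
\partial_sg=-2Z .
\end{equation}
If $\tilde g$ is a Ricci flow, then $g(s):=e^{2(n-1)ks}\,\tilde g\big(\int_0^se^{-2(n-1)k\zeta}\de\zeta\big)$ solves \eqref{eq:flow}. Along \eqref{eq:flow}, with $\Delta_L$ the Lichnerowicz Laplacian,
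\begin{equation}\label{eq:evol}
\partial_sZ=\Delta_LZ+2(n-1)kZ,\qquad \partial_sS=\Delta S+2|Z|^2+2(n-1)kS,\qquad\partial_s\mathrm{dvol}=-S\,\mathrm{dvol}.
\end{equation}

The next lemma is a variant of the local existence theorem of Cheng \cite{Cheng1}. We include a proof because we need an existence time independent of the radius. It uses a conformal completion as in \cite{Hoch}, and a localization of the entropy as in \cite{Wang}.

\begin{lemma}\label{lem:smoothing}
Given $\alpha\in(0,1)$ and $\Lambda\ge1$, there are $\theta\in(0,1)$ and $T>0$ such that the following holds. Let $k\in[-\Lambda,0]$ and $L\ge3$. Let $B_L(p)$ be a relatively compact ball for a smooth metric $g$, on which $S\ge0$ and $P(E)\ge\theta I_0(\vol(E))$ for all $E\subset B_L(p)$. Then there are an open set $D$ with $B_{L-2}(p)\subset D\subset B_L(p)$ and a smooth complete solution of \eqref{eq:flow} on $D\times[0,T]$, with $g(0)=g$ on $B_{L-2}(p)$, such that
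\[
|\cR|\le\frac\alpha s,\qquad \inj_{g(s)}\ge\frac{\sqrt s}{\alpha},\qquad \dist_{g(0)}\le2\dist_{g(s)}+1\qquad\text{for }s\in(0,T].
\]
\end{lemma}

\begin{proof}
Choose a smooth function $d$ on $B_L(p)$ with $|\nabla d|\le2$ and $|d-(L-\frac12-\dist(p,\cdot))|<\frac14$, having $0$ as a regular value. Let $D$ be the component of $\{d>0\}$ containing $p$. Let $F\ge0$ be a fixed smooth function of $d$, equal to $-\log d$ for $d\le\frac12$ and to $0$ for $d\ge1$. The metric $\tilde g:=e^{2F}g$ on $D$ is conformally compact, so it is complete with bounded curvature. It equals $g$ on $B_{L-2}(p)$, and $|\nabla F|_{\tilde g}\le C$. We estimate its entropy, computing everything with respect to $\tilde g$.

Fix $\sigma\in(0,1)$. We have
\[
\Scal_{\tilde g}=e^{-2F}\Scal_g-2(n-1)\Delta F+(n-1)(n-2)|\nabla F|^2 .
\]
Integration by parts gives $\int\Scal_{\tilde g}u^2\ge-\sigma\int|\nabla u|^2-C(n,\Lambda,\sigma)$. Hence $\mathcal W\ge\mathcal W_\sigma-C\tau$, where $\mathcal W_\sigma$ is defined like $\mathcal W$ with $(4-\sigma)|\nabla u|^2$ in place of $4|\nabla u|^2+\Scal\,u^2$.

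Take functions $\chi_j$ of $F$, supported in $\{|F-j\sigma|<\sigma\}$, with $\sum\chi_j^2=1$ and $\sum|\nabla\chi_j|^2\le C\sigma^{-2}$. Put $\mu_j:=\int\chi_j^2u^2$. Jensen's inequality gives $\int u^2\chi_j^2\log\chi_j^2\ge\mu_j\log\mu_j$, and therefore
\[
\mathcal W_\sigma(u,\tau)\ge\sum_{\mu_j>0}\mu_j\,\mathcal W_\sigma\big(\mu_j^{-1/2}\chi_ju,\tau\big)-C\sigma^{-2}\tau .
\]
On $\{|F-j\sigma|<\sigma\}$ the metric $\tilde g$ is $e^\sigma$-biLipschitz to a constant multiple of $g$. So subsets of this set satisfy $P\ge\theta'I_0(\vol)$, with $\theta':=\theta e^{-2n\sigma}$. By symmetrization and the Euclidean logarithmic Sobolev inequality, each $\mathcal W_\sigma$ on the right is at least $\frac n2\log((1-\sigma/4)\theta'^2)$.

Thus, for any $\delta>0$, we get $\boldsymbol\nu(\tilde g,2T')\ge-\delta$ by choosing $\sigma$ and $1-\theta$ small, and then $T'$ small. Apply Theorem \ref{thm:LNN} with a constant $\alpha'$ much smaller than $\alpha$. For $s\le\alpha'T'$, Perelman's noncollapsing theorem \cite[\S4]{Per} and the estimate of \cite{CGT} give $\inj\ge c(n)\sqrt{s/\alpha'}$. By \cite[Lemma 8.3]{Per}, distances shrink by at most $C(n)\sqrt s$. It remains to pass to \eqref{eq:flow} and take $T$ small.
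\end{proof}

\section{Metrics of almost constant curvature}\label{sec:smooth}

Put $m:=n-1\ge2$, and let $\sigma$ be the round metric on $\mathbb S^m$. In this section $O(\eta^a\tau^b)$ denotes a function or tensor on $\mathbb S^m$, depending on a radial variable $\tau$, that is bounded by $C\eta^a\tau^b$ together with its derivatives $(\tau\partial_\tau)^i\nabla_\sigma^j$ up to a certain order. Each step below loses a bounded number of derivatives. We take the integer $J=J(n)$ in the statement so large that at least $5n+20$ derivatives remain at the end.

For a foliation by hypersurfaces $\Sigma_\tau$, we write $\nu$ for the outer unit normal and $\varphi:=|\nabla\tau|^{-1}$ for the lapse. We write $A$ for the shape operator, $H$ for its trace and $\Ao$ for its trace-free part.

\begin{prop}\label{prop:smooth}
There is $J=J(n)$ and, for every $\Lambda\ge1$, there are $\eta_0,c,C>0$ such that the following holds. Let $k\in[-\Lambda,0]$, $R\in[\Lambda^{-1},2\Lambda]$ and $0<\eta\le\eta_0$. Suppose that $\inj(x)\ge R$ and that, on $B_R(x)$,
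\begin{equation}\label{eq:hypsmooth}
|\nabla^j\cR|\le\eta,\qquad|\nabla^jS|\le\eta^2\qquad(0\le j\le J),\qquad\qquad S\ge-\eta^3 .
\end{equation}
Then there is a foliation by spheres $\Sigma_\tau=\partial E_\tau=\{\exp_x((\tau+f(\tau,\vartheta))\vartheta):\vartheta\in\mathbb S^m\}$, for $0<\tau\le R-\sqrt\eta$, such that
\begin{equation}\label{eq:leaves}
f=O(\eta\tau^3),\qquad\varphi=1+O(\eta\tau^2),\qquad\Ao=O(\eta\tau),\qquad H=m\frac{\cs(\tau)}{\sn(\tau)}+O(\eta^2\tau).
\end{equation}
Moreover, setting $\mathfrak e:=|\Ao|^2+|\nabla^\Sigma\varphi|^2+|\varphi-1|^2$, for $\tau\ge R/2$ we have
\begin{equation}\label{eq:deficit}
I_k(\vol(E_\tau))-P(E_\tau)\ge c\int_0^\tau(\tau-\zeta)\int_{\Sigma_\zeta}(|S|+\mathfrak e)\de\zeta-C\eta^3 .
\end{equation}
\end{prop}

\begin{proof}
Let $\Pi_0$, $\Pi_1$ and $\Pi_{\ge2}$ be the projections on the spherical harmonics of degree $0$, of degree $1$, and of degree at least $2$. The linearized scalar curvature at $\sigma$ is
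\[
\mathsf Lh=\dv\dv h-\Delta_\sigma\tr h-(m-1)\tr h .
\]
Integration by parts gives $\Pi_1\mathsf Lh=0$ and $\Pi_0\mathsf Lh=-(m-1)\Pi_0\tr h$.

\step1 We construct the foliation. In geodesic polar coordinates, $g=\mathrm d\tau^2+\sn^2(\tau)(\sigma+h)$, and $h=O(\eta\tau^2)$ by the Jacobi equation. Let $\psi:=\frac12\log\det(\sigma^{-1}(\sigma+h))$. The geodesic spheres have mean curvature $m\cs/\sn+\psi'$, and the Gauss and Riccati equations give
\[
S=\sn^{-2}\mathsf Lh-2\psi''-2(m+1)\frac{\cs}{\sn}\psi'+O(\eta^2).
\]
Recall that $S=O(\eta^2)$. For $\psi_1:=\Pi_1\psi$ we find $(\sn^{m+1}\psi_1')'=O(\eta^2\tau^{m+1})$, so that $\psi_1'=O(\eta^2\tau)$. For $\psi_0:=\Pi_0\psi$ we find
\[
\Big(\sn^{m-1}\cs^2\Big(\frac{\sn}{\cs}\psi_0\Big)'\Big)'=\sn^m\cs\Big(\psi_0''+(m+1)\frac{\cs}{\sn}\psi_0'+\frac{m-1}{\sn^2}\psi_0\Big)=O(\eta^2\tau^m),
\]
so that $\psi_0=O(\eta^2\tau^2)$. Define
\[
f:=\sn^2\,(\Delta_\sigma+m)^{-1}\Pi_{\ge2}\psi'=O(\eta\tau^3),\qquad w:=\partial_\tau f=O(\eta\tau^2).
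\]
Both functions lie in the range of $\Pi_{\ge2}$. The graphs $\Sigma_\tau$ form a foliation with lapse $\varphi=1+w+O(\eta^2\tau^4)$ and with $\Ao=O(\eta\tau)$. Their mean curvature is
\[
H=m\frac\cs\sn+\psi'-\sn^{-2}(\Delta_\sigma+m)f+O(\eta^2\tau)=m\frac\cs\sn+O(\eta^2\tau).
\]
This proves \eqref{eq:leaves}. The induced metric is $\sn^2(\tau)(\sigma+\tilde h)$, with $\tilde h=O(\eta\tau^2)$. Write $P:=P(E_\tau)$ and $W:=\vol(E_\tau)$, and define the area radius $\lambda$ by $P=n\omega_n\lambda^m$. Since $\psi_0=O(\eta^2\tau^2)$ and $\Pi_0f=0$, we have $\lambda=\sn(\tau)(1+O(\eta^2\tau^2))$.

\step2 We bound the total scalar curvature of the leaves in terms of the lapse. Let $\partial_\perp:=\varphi\nu$, and let $\Scal_\Sigma$ be the scalar curvature of a leaf. Then
\begin{equation}\label{eq:jacobi}
\partial_\perp H=-\Delta_\Sigma\varphi+\frac12\Big(\Scal_\Sigma-\Scal-|\Ao|^2-\frac{m+1}mH^2\Big)\varphi .
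\end{equation}
By \eqref{eq:leaves} the left side is $-m\sn^{-2}+O(\eta^2)$, while $\Scal+\frac{m+1}mH^2=m(m+1)\sn^{-2}+O(\eta^2)$. Comparing the terms of first order gives
\begin{equation}\label{eq:lapse}
\mathsf L\tilde h=2(\Delta_\sigma+m)w+O(\eta^2\tau^2).
\end{equation}
Decompose $\tilde h=2u\sigma+\mathcal L_Y\sigma+h^{TT}$, with $h^{TT}$ trace-free and divergence-free. Then $\mathsf L\tilde h=-2(m-1)(\Delta_\sigma+m)u$, and \eqref{eq:lapse} gives
\[
\Pi_{\ge2}u=-\frac w{m-1}+O(\eta^2\tau^2).
\]
Set $\mathcal D(w):=\fint_{\mathbb S^m}(|\nabla w|^2-mw^2)$. The second variation of the normalized Einstein--Hilbert functional at the round sphere \cite[Section 4.G]{Besse} reads
\[
\lambda^2\fint_{\Sigma_\tau}\Scal_\Sigma=m(m-1)+(m-1)(m-2)\mathcal D(\Pi_{\ge2}u)-\frac14\fint_{\mathbb S^m}\big(|\nabla h^{TT}|^2+2|h^{TT}|^2\big)+O(\|\tilde h\|_{C^2}^3).
\]
Consequently
\begin{equation}\label{eq:EH}
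\fint_{\Sigma_\tau}\Scal_\Sigma\le\frac{m(m-1)}{\lambda^2}+\frac{m-2}{m-1}\,\frac{\mathcal D(w)}{\sn^2}+C\eta^3 .
\end{equation}

\step3 We differentiate the averaged mean curvature $\bar H:=P'/W'=\int_{\Sigma_\tau}H\varphi\big/\int_{\Sigma_\tau}\varphi$. Differentiating $\int_{\Sigma_\tau}(H-\bar H)\varphi=0$ gives
\[
\bar H'W'=\int_{\Sigma_\tau}\varphi\,\partial_\perp H+\int_{\Sigma_\tau}(H-\bar H)(\partial_\perp\varphi+H\varphi^2).
\]
Here $H-\bar H=O(\eta^2\tau)$ is orthogonal to $\varphi$, and $\partial_\perp\varphi+H\varphi^2=m(\cs/\sn)\varphi+O(\eta\tau)$. So the last integral is $O(\eta^3)P$. For the same reason, $\int_{\Sigma_\tau}(H^2-\bar H^2)\varphi^2=O(\eta^3)P$. Put
\[
q:=\frac{\bar H'P}{W'},\qquad\kappa:=m(m+1)k+\frac{m+1}m\bar H^2,\qquad\hat w:=\frac{\varphi}{\fint_{\Sigma_\tau}\varphi}-1=w+O(\eta^2\tau^2).
\]
We use \eqref{eq:jacobi}, the identity $\fint_{\Sigma_\tau}\hat w=0$, the expansion $\Scal_\Sigma-\kappa=-2m\sn^{-2}+O(\eta)$, and finally \eqref{eq:lapse}. This gives
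\begin{align*}
2q&=\fint_{\Sigma_\tau}\Big(2|\nabla^\Sigma\hat w|^2+(\Scal_\Sigma-\kappa-S-|\Ao|^2)(1+\hat w)^2\Big)+O(\eta^3)\\
&=\fint_{\Sigma_\tau}(\Scal_\Sigma-\kappa-S-|\Ao|^2)+\frac2{\sn^2}\fint_{\mathbb S^m}\big(|\nabla w|^2-mw^2+w\,\mathsf L\tilde h\big)+O(\eta^3)\\
&=\fint_{\Sigma_\tau}(\Scal_\Sigma-\kappa-S-|\Ao|^2)-\frac{2\mathcal D(w)}{\sn^2}+O(\eta^3).
\end{align*}
The coefficient $2$ exceeds the coefficient $\frac{m-2}{m-1}$ in \eqref{eq:EH}. Moreover $\mathcal D(w)\ge c\|w\|_{H^1}^2$, because $w=\Pi_{\ge2}w$, and $S\ge|S|-2\eta^3$. We conclude that
\begin{equation}\label{eq:gain}
\frac{m(m-1)}{\lambda^2}-\kappa-2q\ge\frac m{m-1}\frac{\mathcal D(w)}{\sn^2}+\fint_{\Sigma_\tau}(S+|\Ao|^2)-C\eta^3\ge c\fint_{\Sigma_\tau}(|S|+\mathfrak e)-C\eta^3 .
\end{equation}

\step4 We integrate twice. Consider the Hawking-type mass
\[
\mathfrak m:=\lambda^{m-1}\big(1-k\lambda^2-m^{-2}\lambda^2\bar H^2\big),
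\]
which tends to $0$ as $\tau\to0$. Since $\lambda'=\lambda\bar HW'/(mP)$, we have
\[
\mathfrak m'=\frac{\lambda^{m+1}\bar HW'}{m^2P}\Big(\frac{m(m-1)}{\lambda^2}-\kappa-2q\Big).
\]
The first factor is comparable to $\tau^m$. With $\Gamma(\zeta):=\int_{\Sigma_\zeta}(|S|+\mathfrak e)$, inequality \eqref{eq:gain} yields $\mathfrak m(\tau)\ge c\int_0^\tau\Gamma-C\eta^3\tau^{m+1}$.

Let $W_0:=v(n,k,\sn^{-1}(\lambda))$, so that $I_k(W_0)=P$, and let $y:=\mathfrak m\lambda^{1-m}/(1-k\lambda^2)\le1$. Then
\[
(W-W_0)'=W'\Big(1-\frac{\lambda\bar H}{m\sqrt{1-k\lambda^2}}\Big)=W'\big(1-\sqrt{1-y}\big)\ge\frac12W'y\ge c\tau\int_0^\tau\Gamma-C\eta^3 .
\]
Hence $W-W_0\ge c\int_0^\tau(\tau^2-\zeta^2)\Gamma(\zeta)\de\zeta-C\eta^3$. For $\tau\ge R/2$, the derivative $I_k'$ lies between two positive constants on the interval with endpoints $W_0$ and $W$. This gives \eqref{eq:deficit}.
\end{proof}

\section{The local reverse isoperimetric inequality}\label{sec:flow}

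\subsection{Estimates along the flow}

Fix $a:=10^{-3}$, $\beta:=1/(20n)$, and an integer $N\ge N_0(n)$, with $N_0(n)$ large. Let $k\in[-\Lambda,0]$, $r\in[\Lambda^{-1},\Lambda]$ and $V:=v(n,k,r)$. Constants $c,C$ depend only on $n,\Lambda,N$, and so do the small constants $\eps_0$ and $t_0\le\eps_0/2$. We consider a smooth complete solution of \eqref{eq:flow} on $D\times[0,T]$ such that
\begin{equation}\label{eq:F}
|\cR|\le\eps/s,\qquad\inj_{g(s)}\ge\sqrt s ,
\end{equation}
where $\eps=\eps(n)$ is small. We only consider times $0\le s\le t\le\min\{t_0,T\}$.

Shi's estimates \cite{ShiW} give $|\nabla^j\Rm|\le C_js^{-1-j/2}$. Since $|Z|\le C(n)\eps/s$, the metrics $g(s')$ with $s\le s'\le t$ are mutually biLipschitz with constant $(t/s)^{C(n)\eps}$. We fix $\eps$ so small that, in each estimate below, the product of all the factors arising from these comparisons is at most $s^{-a}$. We write $\bar g:=g(t)$, with connection $\bar\nabla$. Unless otherwise indicated, norms, measures and balls refer to $\bar g$, while $\nabla$ and $\Delta$ at time $s$ refer to $g(s)$. From the evolution of the Christoffel symbols,
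\begin{equation}\label{eq:conn}
|\nabla^{g(s)}-\bar\nabla|\le Cs^{-a}\int_s^t|\nabla Z|\de s',\qquad\text{and likewise}\qquad|\nabla^{g(s)}-\bar\nabla|\le Cs^{-1/2-a}.
\end{equation}

Let $\mathcal O\subset D$ be an open set on which $S\ge0$ at time $0$. We assume that $\mathcal O$ carries a metric $b$ making it isometric to an open subset of $\Mk$, and we fix $o\in\mathcal O$.

\begin{defn}\label{def:A}
Let $\rho\le3r+2$ and $U:=B_{g(t)}(o,\rho)$. We say that $\mathcal A_N(t,\rho)$ holds if
\begin{itemize}
\item[(A1)] $U\Subset\mathcal O$ and $\|g(t)-b\|_{C^3(U,b)}\le\eps_0-t$;
\item[(A2)] $\int_U|S(t)|\le t^N$;
\item[(A3)] $|\cR(t)|\le t^{0.4N}$ on $U$.
\end{itemize}
\end{defn}

For $\eps_0$ small, (A1) implies that the exponential maps of $\bar g$ are $C^1$-close to those of $b$ on balls contained in $U$. In particular, if $B(x,R)\subset U$ and $R\le2r$, then $\inj_{\bar g}(x)\ge R$. We set
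\[
\ell:=t^\beta,\qquad U_j:=B(o,\rho-j\ell).
\]

The following lemma says that the scalar curvature at time $t$ controls the Ricci curvature at all earlier times.

\begin{lemma}\label{lem:energy}
Assume \emph{(A1)}, and let $\delta:=\int_U|S(t)|+t^{N+1}$. Then the following hold.
\begin{itemize}
\item[(i)] $S\ge-Cs^{2N}$ on $U_1\times[0,t]$, and $\int_{U_2}|S(t/2)|\le C\delta$.
\item[(ii)] $|\nabla^jS|+|\nabla^jZ|^2\le C_jt^{-j-n}\delta$ on $U_3\times[t/2,t]$, for all $j\ge0$.
\item[(iii)] Let $\Sigma\subset U_3$ be a hypersurface whose intersection with each ball of radius $\xi$ has area at most $C_0\xi^{n-1}$. At each time $s\in(0,t]$,
\[
\int_{U_3}\big(|S|+s|Z|^2+s^2|\nabla Z|^2\big)\le Cs^{-2a}\delta,\qquad\int_\Sigma\big(|S|+s|Z|^2\big)\le CC_0\,s^{-1/2-2a}\delta .
\]
\end{itemize}
\end{lemma}

\begin{proof}
We use cutoff functions $0\le\chi\le1$, independent of time, with $|\bar\nabla\chi|^2+|\bar\nabla^2\chi|\le C\ell^{-2}$. They are obtained by mollifying functions of the distance from $o$. By \eqref{eq:conn},
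\[
|\nabla\chi|^2_{g(s)}+|\Delta\chi|\le Cs^{-3/4}.
\]
Let $p:=16(N+4)$.

First take $\chi$ compactly supported in $U$ and equal to $1$ on $U_1$. By \eqref{eq:evol}, the function $u:=-e^{-2(n-1)ks}S$ is a subsolution of the heat equation. Moreover $u\le C/s$, and $u\le0$ on $U$ at time $0$. At a positive spatial maximum of $\chi^pu$,
\[
\partial_s(\chi^pu)\le Cs^{-3/4}\chi^{p-2}u\le Cs^{-3/4-2/p}(\chi^pu)^{1-2/p}.
\]
Integrating, we get $\chi^pu\le Cs^{p/8-1}$. Thus $S\ge-Cs^{p/8-1}$ on $U_1$, which proves the first claim in (i).

Next take $\chi$ supported in $U_1$ and equal to $1$ on $U_2$. In this paragraph norms and measures refer to the metric at the current time. Let $y(s):=\int\chi^pS$. By the lower bound just proved, $\int\chi^p|S|\le y+Cs^{p/8-2}$. By Young's inequality,
\[
|\Delta\chi^p|\le Cs^{-3/4}\chi^{p-2}\le\frac a{2s}\chi^p+Cs^{p/8-1}.
\]
Also $|2(n-1)k-S|\le a/(2s)$, if $\eps$ and $t_0$ are small. Hence \eqref{eq:evol} gives
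\[
y'=\int\Big(S\Delta\chi^p+\chi^p\big(2|Z|^2+(2(n-1)k-S)S\big)\Big)\ge2\int\chi^p|Z|^2-\frac asy-Cs^{p/8-3}.
\]
Multiplying by $s^a$ and integrating from $s$ to $t$, we obtain
\begin{equation}\label{eq:back}
\int_{U_2}|S(s)|+\int_s^t\!\!\int_{U_2}|Z|^2\de s'\le C(t/s)^a\delta .
\end{equation}
This completes the proof of (i).

Finally let $z\in U_3$. The ball $B_{g(s)}(z,\sqrt s)$ is contained in $B(z,C\sqrt t)\subset U_2$. On $\mathcal Q:=B_{g(s)}(z,\sqrt s)\times[s/2,s]$ the flow has uniformly bounded geometry at scale $\sqrt s$. Apply interior estimates for linear parabolic systems to the first equation in \eqref{eq:evol}, and then to the second one, regarding $2|Z|^2$ as a source. In terms of $g(s)$ they give
\begin{equation}\label{eq:mean}
\big(s^{j/2}|\nabla^jS|+s^{j+1}|\nabla^jZ|^2\big)(z,s)\le C_js^{-n/2}\iint_{\mathcal Q}\Big(\frac{|S|}s+|Z|^2\Big).
\end{equation}
Together with \eqref{eq:back}, this gives (ii). To get (iii), integrate \eqref{eq:mean} over $z\in U_3$ or over $z\in\Sigma$, and use Fubini's theorem and \eqref{eq:back}. Up to the biLipschitz factors, the set of those $z$ for which $B_{g(s)}(z,\sqrt s)$ contains a given point has volume at most $Cs^{n/2}$, and meets $\Sigma$ in area at most $CC_0s^{(n-1)/2}$.
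\end{proof}

\subsection{The iteration}

\begin{prop}\label{prop:step}
Let $3r+1\le\rho\le3r+2$ and assume $\mathcal A_N(t,\rho)$. Suppose that every smooth domain $E\Subset\mathcal O$ with $\vol_{g(0)}(E)=V$ satisfies
\begin{equation}\label{eq:H}
P_{g(0)}(E)\ge I_k(V)-t^{N+1}.
\end{equation}
Then $\mathcal A_N(t/2,\rho-12t^\beta)$ holds.
\end{prop}

\begin{proof}
By (A2), Lemma \ref{lem:energy} holds with $\delta\le2t^N$. Put $\eta:=t^{0.35N}$.

\step1 We choose a competitor. Interpolating at scale $\sqrt t$ between (A3) and Shi's estimate of order $20J$ gives
\[
|\nabla^j\cR(t)|\le Ct^{0.38N-1-J}\le\eta\qquad\text{on $U_3$, for $j\le J$.}
\]
By Lemma \ref{lem:energy}(i) and (ii), the other conditions in \eqref{eq:hypsmooth} also hold for $\bar g$ on $U_3$.

Let $x$ be any point with $B(x,r+\ell)\subset U_3$, and let $\Sigma_\tau=\partial E_\tau$ be the foliation given by Proposition \ref{prop:smooth} for $\bar g$, with $R=r+\ell$. We have $\vol_{\bar g}(E_\tau)=v(n,k,\tau)+O(\eta)$. By \eqref{eq:evol} and Lemma \ref{lem:energy}(iii),
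\begin{equation}\label{eq:volchange}
|\vol_{g(0)}(E_\tau)-\vol_{\bar g}(E_\tau)|\le Ct^{N+1-3a}.
\end{equation}
So there is $\tau_*\in(r-\ell/2,r+\ell/2)$ such that $E:=E_{\tau_*}$ has $\vol_{g(0)}(E)=V$. Write $\Sigma:=\partial E$, and set
\[
Q:=\int_0^{\tau_*}(\tau_*-\tau)\int_{\Sigma_\tau}\big(|S(t)|+\mathfrak e\big)\de\tau .
\]
From \eqref{eq:deficit}, \eqref{eq:H}, \eqref{eq:volchange} and $\eta^3=t^{1.05N}$, we get
\begin{equation}\label{eq:Q1}
cQ\le P_{g(0)}(E)-P_{\bar g}(E)+Ct^{N+1/2}.
\end{equation}

\step2 We estimate the change of perimeter, and prove that
\begin{equation}\label{eq:Q}
Q\le Ct^{N+1/3}.
\end{equation}
A direct bound by $\int_\Sigma|Z|$ would only be of order $t^{N/2}$. We remove the linear term by the Pohozaev identity for the Einstein tensor, cf.\ \cite{Sch}.

The tensor $G:=Z-\frac12Sg(s)$ is divergence-free for $g(s)$, and $\tr G=(1-\frac n2)S$. If $\nu_s$ is the unit normal to $\Sigma$ for $g(s)$, then
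\[
\frac{\mathrm d}{\mathrm ds}P_{g(s)}(E)=\int_\Sigma\Big(G(\nu_s,\nu_s)-\frac S2\Big)\de A_{g(s)},\qquad|\nu_s-\nu_t|\le Cs^{-a}\int_s^t|Z|\de s'.
\]
Consider the Lipschitz vector field $X:=\sn(\tau)\nu$ on $E$, where $\nu$ is the $\bar g$-normal to the foliation. It is independent of $s$, and it equals $\sn(\tau_*)\nu_t$ on $\Sigma$. For $Y$ tangent to the leaves we have $\bar\nabla_YX=\sn(\tau)AY$, while
\[
\bar\nabla_\nu X=\varphi^{-1}\cs(\tau)\nu-\sn(\tau)\nabla^\Sigma\log\varphi .
\]
Thus, by \eqref{eq:leaves},
\[
\bar\nabla X=\cs(\tau)\,\mathrm{Id}+\Xi,\qquad|\Xi|\le C(\mathfrak e^{1/2}+\eta^2).
\]
The divergence theorem for $g(s)$ now gives
\[
\Big|\int_\Sigma G(X,\nu_s)\de A_{g(s)}\Big|=\Big|\int_E\langle G,\nabla X\rangle_{g(s)}\,\mathrm{dvol}_{g(s)}\Big|\le Cs^{-a}\int_E\Big(|S|+|Z||\Xi|+|Z|\int_s^t|\nabla Z|\de s'\Big),
\]
where we used \eqref{eq:conn}. Combining these facts,
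\begin{align*}
\Big|\frac{\mathrm d}{\mathrm ds}P_{g(s)}(E)\Big|\le Cs^{-a}\Big(&\int_\Sigma|S|+\int_E|S|+\|Z\|_{L^2(\Sigma)}\int_s^t\|Z\|_{L^2(\Sigma)}\de s'\\
&+\|Z\|_{L^2(E)}\int_s^t\|\nabla Z\|_{L^2(E)}\de s'+\int_E|Z||\Xi|\Big).
\end{align*}
Lemma \ref{lem:energy}(iii) applies uniformly to all the leaves. At time $s$ it gives
\[
\|Z\|_{L^2(\Sigma_\tau)}\le Cs^{-3/4-a}t^{N/2},\qquad\|Z\|_{L^2(E)}+s^{1/2}\|\nabla Z\|_{L^2(E)}\le Cs^{-1/2-a}t^{N/2},
\]
and $\int_\Sigma|S|+\int_E|S|\le Cs^{-1/2-2a}t^N$. So, after integration over $s\in(0,t)$, the first four terms contribute at most $Ct^{N+1/2-3a}$. By the coarea formula, the last term contributes at most
\[
Ct^{N/2+1/4-2a}\int_0^{\tau_*}\|\Xi\|_{L^2(\Sigma_\tau)}\de\tau\le Ct^{N/2+1/4-2a}\big(|\log t|^{1/2}Q^{1/2}+\eta^2\big).
\]
Here we applied the Cauchy--Schwarz inequality with weight $\tau_*-\tau$ on $(0,\tau_*-t^N)$, and the bound $|\Xi|\le C$ on the remaining interval. Inserting these estimates in \eqref{eq:Q1} and absorbing $Q^{1/2}$ by Young's inequality, we obtain \eqref{eq:Q}.

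\step3 We improve the bounds at time $t$. Let $y\in U_8$. Let $v_0\in T_yD$ be the initial direction of a minimizing geodesic from $y$ to $o$, chosen arbitrarily if $y=o$. For a unit vector $v$ with $|v-v_0|\le c\ell$, put $x:=\exp_y((r-3\ell)v)$. If $\dist(o,y)\ge r$, then $B(x,r+\ell)\subset B(o,\dist(o,y)+5\ell)$. Otherwise $B(x,r+\ell)\subset B(o,3r)$. In both cases $B(x,r+\ell)\subset U_3$, so \eqref{eq:Q} holds for the foliation centered at $x$.

The ball $B(y,\ell)$ lies in the annulus $\{r/2\le\tau\le r-\ell\}$, on which $\tau_*-\tau\ge\ell/2$. Hence $\int_{B(y,\ell)}|S(t)|\le C\ell^{-1}t^{N+1/3}$. Covering $U_8$ by $C\ell^{-n}$ such balls, and using $(n+1)\beta<1/12$, we get
\begin{equation}\label{eq:Simp}
\int_{U_8}|S(t)|\le Ct^{N+1/4}.
\end{equation}

Similarly, the integral of $\mathfrak e$ over the annulus is at most $t^N$. By \eqref{eq:leaves}, $\Ao$ and $\varphi-1$ are bounded in $C^{5n+20}$ there, in the coordinates $(\tau,\vartheta)$. The Gagliardo--Nirenberg inequality then gives
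\[
\|\Ao\|_{C^2}+\|\varphi-1\|_{C^2}\le Ct^{0.45N}
\]
on the annulus. We insert this, together with $A=(\cs/\sn)\mathrm{Id}+\Ao+O(\eta^2)$, in the Riccati equation
\[
\mathcal L_{\varphi\nu}A=-\nabla_\Sigma^2\varphi-\varphi\big(A^2+\Rm(\cdot,\nu)\nu\big).
\]
Since $(\cs/\sn)'+(\cs/\sn)^2=-k$, it follows that $|\cR(\cdot,\nu)\nu|\le Ct^{0.45N}$. At $y$ we have $|\nu+v|\le C\eta$ and $|\cR|\le\eta$. Hence
\[
|\cR_y(\cdot,v)v|\le Ct^{0.45N}\qquad\text{for all unit vectors $v$ with }|v-v_0|\le c\ell .
\]
The expression $\cR_y(\cdot,v)v$ is quadratic in $v$, so the same bound holds for all unit vectors up to a factor $C\ell^{-2}$. An algebraic curvature tensor is determined by its sectional curvatures, and therefore
\begin{equation}\label{eq:Rimp}
|\cR(t)|\le Ct^{0.44N}\qquad\text{on }U_8 .
\end{equation}

\step4 We pass to time $t/2$. Integrating \eqref{eq:flow} and using Lemma \ref{lem:energy}(ii), we get
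\[
\|g(t/2)-g(t)\|_{C^3(U_3,b)}\le t^{N/3}.
\]
So $U':=B_{g(t/2)}(o,\rho-12\ell)$ is contained in $U_{10}$, and (A1) holds on $U'$ at time $t/2$. Lemma \ref{lem:energy}(i), applied to $U_8$ in place of $U$, and \eqref{eq:Simp} give
\[
\int_{U'}|S(t/2)|\,\mathrm{dvol}_{g(t/2)}\le Ct^{N+1/4}\le(t/2)^N .
\]
Finally, $|\partial_s\cR|\le C(|\nabla^2Z|+|Z|/t)\le t^{0.45N}$ on $U_3\times[t/2,t]$. With \eqref{eq:Rimp} this gives $|\cR(t/2)|\le Ct^{0.44N}\le(t/2)^{0.4N}$ on $U'$.
\end{proof}

We also require that $12\sum_{j\ge0}(2^{-j}t_0)^\beta\le1$. Then, starting from $\mathcal A_N(t,3r+2)$, Proposition \ref{prop:step} can be iterated as long as \eqref{eq:H} holds, and the radius stays at least $3r+1$.

\subsection{Proof of Theorem \ref{thm:local}}

Suppose that the theorem fails. Then there are $\theta_i\to1$, $L_i\to\infty$, $k_i\to k_\infty$, and balls $B_{L_i}(p_i)\subset(M_i,g_i)$ that satisfy its hypotheses but neither (1) nor (2). Let $r_i$ be defined by $v(n,k_i,r_i)=V$, and enlarge $\Lambda$ so that $r_i\in[\Lambda^{-1},\Lambda]$. Fix $N=N_0(n)$. We run the iteration twice: first at a small scale, to obtain the starting condition, and then at the scale of $V$.

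\step1 Let $t_0$ and $\eps_0$ be the constants corresponding to the exponent $2N$ and to $\Lambda=1$. Let $\alpha\le\eps(n)$ be small. For large $i$, Lemma \ref{lem:smoothing} gives flows $g_i(s)$ on $D_i\times[0,T]$ satisfying \eqref{eq:F}, with $T$ independent of $i$. By the distance estimate in that lemma, all the sets used below lie in $B_{L_i-2}(p_i)$, where $g_i(0)=g_i$.

Fix $r_0\in(0,1)$ with $r_0^2\le\min\{T,\Lambda^{-1}\}$, and rescale the flows parabolically by $r_0^{-2}$. The model curvature becomes $k_ir_0^2\in[-1,0]$. At the rescaled time $t_0$ we have $|\cR|\le\alpha/t_0$ and $\inj\ge\sqrt{t_0}/\alpha$. By interpolation with Shi's estimates, any fixed number of derivatives of $\cR$ is also small if $\alpha$ is small. So, for a suitable $\alpha=\alpha(n)$, condition $\mathcal A_{2N}(t_0,5)$ holds with $r=1$ around every point $o\in B_{L_i/2}(p_i)$. Here $\mathcal O$ is the ball of radius $6$ about $o$ at time $t_0$, and $b$ is the model metric in normal coordinates.

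Since $\theta_i\to1$, there are integers $j_i\to\infty$ such that \eqref{eq:H}, with exponent $2N$ and volume $v(n,k_ir_0^2,1)$, holds at all the times $2^{-j}t_0$ with $j\le j_i$. We apply Proposition \ref{prop:step} $j_i$ times and scale back. This gives times $t_i\to0$ such that, for every $o\in B_{g_i(t_i)}(p_i,L_i/10)$, the ball $B=B_{g_i(t_i)}(o,4r_0)$ satisfies (A1) after rescaling, and
\begin{equation}\label{eq:small}
\int_B|S(t_i)|\le Ct_i^{2N},\qquad\sup_B|\cR(t_i)|\le Ct_i^{0.8N},\qquad\inj_{g_i(t_i)}(o)\ge r_0 .
\end{equation}

\step2 By \eqref{eq:small} and interpolation with Shi's estimates, the first $J$ derivatives of $\cR(t_i)$ tend to zero on $B_{g_i(t_i)}(p_i,L_i/10)$. So a subsequence of $(D_i,g_i(t_i),p_i)$ converges in the pointed $C^3$ sense to a complete manifold $M_\infty$ of constant curvature $k_\infty$. We claim that $M_\infty=\mathbb M^n_{k_\infty}$.

Let $E\subset M_\infty$ be a smooth domain, and let $E_i\subset D_i$ be the corresponding domains. Apply Lemma \ref{lem:energy}(iii), after rescaling, on a bounded number of the balls in \eqref{eq:small}. We get
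\[
\int_0^{t_i}s^{-a}\Big(\int_{E_i}|S|+\int_{\partial E_i}|Z|\Big)\de s\longrightarrow0 .
\]
So the volume and perimeter of $E_i$ with respect to $g_i(0)=g_i$ converge to those of $E$. Hence $P(E)\ge I_{k_\infty}(\vol(E))$. In particular $M_\infty$ is not compact, since otherwise we could take $E=M_\infty$. By approximation, the inequality holds for all bounded sets of finite perimeter. The volume $\mu(\rho)$ of the ball of radius $\rho$ about a point therefore satisfies $\mu'\ge I_{k_\infty}(\mu)$ almost everywhere, and so $\mu(\rho)\ge v(n,k_\infty,\rho)$. The rigidity in the Bishop--Gromov theorem proves the claim.

\step3 By Step 2 and \eqref{eq:small}, for large $i$ condition $\mathcal A_N(t_i,3r_i+2)$ holds at the original scale, with $o=p_i$ and $r=r_i$. Fix such an $i$. Since (1) fails, \eqref{eq:H} holds for every $t$. So Proposition \ref{prop:step} can be iterated indefinitely, and $\mathcal A_N(2^{-j}t_i,\rho_j)$ holds for all $j$, with $\rho_j\ge3r_i+1$.

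The flow is smooth up to time $0$, so we can let $j\to\infty$ in (A1) and (A3). On $B_{3r_i}(p_i)$ the metric $g_i$ has constant curvature $k_i$ and is $\eps_0$-close to $b$ in $C^3$. In particular $\inj(p_i)\ge r_i$, and $B_{r_i}(p_i)$ is isometric to the ball of volume $V$ in $\mathbb M^n_{k_i}$. Thus (2) holds, a contradiction.\qed

\section{The existence theorem}\label{sec:exist}

The splitting of a minimizing sequence in Step 2 below is due to Ritor\'e and Rosales \cite{RR}, and the replacement of the lost volume follows the scheme of \cite{MN,AFP}.

\begin{proof}[Proof of Theorem \ref{thm:main}]
\step1 We claim that, for every $W>0$ and every bounded set $B\subset M$, there is a bounded set $E$ at positive distance from $B$ such that
\begin{equation}\label{eq:far}
\vol(E)=W,\qquad P(E)\le I_k(W).
\end{equation}
Let $\theta$ and $L$ be given by Theorem \ref{thm:local} for the volume $W$ and $\Lambda:=|k|+1$, and let $\theta'\in(\theta,1)$. By Definition \ref{def:inf} there is a ball $B_{L+2}(p)$, disjoint from $B\cup\mathcal C$, whose subsets satisfy $P\ge\theta'I_k(\vol)$. If $g$ is smooth, Theorem \ref{thm:local} gives \eqref{eq:far}.

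If $g$ is continuous, let $g_j$ be the approximating metrics and put $k_j:=k-\eps_j/(n(n-1))$. For large $j$, Theorem \ref{thm:local} applies to $g_j$ and $k_j$. It gives sets $E_j\subset B_{L+1}(p)$ with $\vol_{g_j}(E_j)=W$ and $P_{g_j}(E_j)\le I_{k_j}(W)$. A subsequence converges in $L^1$, and its limit satisfies \eqref{eq:far} by lower semicontinuity.

In particular $I(V)\le I_k(V)$. More generally,
\begin{equation}\label{eq:upper}
I(V)\le P(\Omega')+I_k(V-\vol(\Omega'))\qquad\text{for every bounded $\Omega'$ with }\vol(\Omega')<V .
\end{equation}

\step2 Let $\Omega_i$ be a minimizing sequence of volume $V$. Up to a subsequence it converges in $L^1_{\rm loc}$ to a set $\Omega$. Put $W:=V-\vol(\Omega)$. If $W=0$, the convergence holds in $L^1$ and $\Omega$ is an isoperimetric region. So assume $W>0$.

Fix $o\in M$. Choose $R_i\to\infty$ so slowly that $\vol(\Omega_i\cap B_{2R_i}(o))\to\vol(\Omega)$. By \eqref{eq:cut} there are $\rho_i\in(R_i,2R_i)$ such that
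\[
P(\Omega_i\cap B_{\rho_i}(o))+P(\Omega_i\setminus B_{\rho_i}(o))\le P(\Omega_i)+2V/R_i .
\]
The sets $\Omega_i\setminus B_{\rho_i}(o)$ leave every compact set, and their volumes tend to $W$. Apply Definition \ref{def:inf} and Lemma \ref{lem:carve} to them, and then let $\theta\to1$ and $L\to\infty$. With the lower semicontinuity of the perimeter, this gives
\begin{equation}\label{eq:lower}
I(V)\ge P(\Omega)+I_k(W).
\end{equation}

\step3 We show that $\Omega$ is bounded. Let $\mu(R):=\vol(\Omega\setminus B_R(o))$. By \eqref{eq:lower}, by \eqref{eq:upper} with $\Omega'=\Omega\cap B_R(o)$, and by the concavity of $I_k$,
\[
P(\Omega)\le P(\Omega\cap B_R(o))+I_k'(W)\mu(R).
\]
By Definition \ref{def:inf} and Lemma \ref{lem:carve}, $P(\Omega\setminus B_R(o))\ge\frac12I_0(\mu(R))$ for large $R$. Combining these inequalities with \eqref{eq:cut}, we get
\[
\tfrac12I_0(\mu(R))\le-2\mu'(R)+I_k'(W)\mu(R)\qquad\text{for a.e. large }R .
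\]
Since $\mu(R)\to0$, it follows that $(\mu^{1/n})'\le-c<0$ at almost every large $R$ with $\mu(R)>0$. Hence $\mu$ vanishes for large $R$.

\step4 Let $E$ satisfy \eqref{eq:far} and lie at positive distance from $\Omega$. Then $\Omega\cup E$ has volume $V$, and by \eqref{eq:lower} its perimeter is at most $I(V)$. So it is an isoperimetric region.

Finally, suppose that $g$ is smooth and that no open subset of $M\setminus\mathcal C$ has constant curvature $k$. Then alternative (2) of Theorem \ref{thm:local} is excluded, and the inequality in \eqref{eq:far} can be taken strict. This gives $I(V)<I_k(V)$. It also gives $P(\Omega\cup E)<I(V)$ if $W>0$, which is impossible. So $W=0$.
\end{proof}

\section{Applications and examples}\label{sec:appl}

\begin{proof}[Proof of Corollary \ref{cor:main}]
It suffices to verify Definition \ref{def:inf}.

In case (b), a set of diameter at most $L$ that lies far enough out has a neighborhood which is biLipschitz to an open subset of $\Mk$, with constant as close to $1$ as we like. The required inequality follows, because $I_k(\lambda v)\ge\lambda I_k(v)$ for $\lambda\in(0,1)$.

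In case (a), suppose that there are $\theta<1$ and sets $E_i$, of bounded diameter and leaving every compact set, with $P(E_i)<\theta I_k(\vol(E_i))$. Their volumes are bounded by the Bishop--Gromov theorem, so we may assume that they converge to some $v\ge0$. By volume convergence \cite{Col}, $M$ converges to $\Mk$ in the pointed measured Gromov--Hausdorff sense along any diverging sequence of base points.

Suppose first that $v>0$. Under such convergence and a lower Ricci bound, uniformly bounded sets of uniformly bounded perimeter subconverge, with convergence of the volumes and lower semicontinuity of the perimeters \cite[Proposition 3.3, Corollary 3.4 and Proposition 3.6]{ABS}. We obtain a subset of $\Mk$ of volume $v$ and perimeter at most $\theta I_k(v)$, which is impossible.

Suppose now that $v=0$, and let $\theta'\in(\theta,1)$. By a theorem of Cavalletti and Mondino \cite{CM}, there is $\delta=\delta(n,\theta')>0$ with the following property: if $\Ric\ge-\delta$ on $B_1(y)$ and $\vol(B_1(y))\ge(1-\delta)\omega_n$, then all subsets of $B_\delta(y)$ satisfy $P\ge\theta'I_0(\vol)$. By volume convergence, after a fixed rescaling these assumptions hold at all points $y$ outside a compact set. Lemma \ref{lem:carve}, with $k=0$ and a small fixed $L$, then gives $P(E_i)\ge(\theta'-o(1))I_0(\vol(E_i))$. Since $I_k/I_0\to1$ at zero, this is again a contradiction.
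\end{proof}

The next example shows that Corollary \ref{cor:main}(a) fails without a lower Ricci bound. It is a version, with positive scalar curvature and Gromov--Hausdorff asymptotics, of the example with bubbles in \cite[Section 4.3]{AFP}.

\begin{example}\label{ex:tree}
Let $n\ge3$. The Gromov--Lawson connected sum \cite{GL} of unit spheres along a binary tree of depth $d$ has positive scalar curvature, volume at least $c2^d$, and diameter at most $Cd$. Rescaling, we obtain closed manifolds of positive scalar curvature with any prescribed volume and arbitrarily small diameter. Choose such manifolds $Y_j$ with $\diam Y_j\to0$, whose volumes take every positive rational value infinitely often.

The metric $\big(1+(1+|x|^2)^{-(n-2)/2}\big)^{4/(n-2)}g_{\rm eu}$ on $\R^n$ is asymptotically flat and has positive scalar curvature. Attach $Y_j$ to it at a point $x_j$ with $|x_j|=2^j$, through a neck of positive scalar curvature whose diameter, volume and cross-sectional area tend to zero \cite{GL,Dod}. The resulting manifold has $\Scal>0$ and is GH-asymptotic to $\R^n$. Cutting off a suitable $Y_j$ at its neck and adding a small ball shows that $I(V)=0$ for every $V>0$. Hence there are no isoperimetric regions.
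\end{example}

\begin{remark}
Neither hypothesis of Theorem \ref{thm:main} can be removed. A Cartan--Hadamard $3$-manifold whose sectional curvature is negative and tends to zero at infinity satisfies the Euclidean isoperimetric inequality. Its scalar curvature tends to zero, but it has no isoperimetric regions \cite[Section 3]{AFP}. On the other hand, for every $n\ge3$ there are complete noncompact manifolds of positive sectional curvature without isoperimetric regions of small volume \cite{AG}.
\end{remark}

\end{document}
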